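# Asymptotic weight-one syzygies and $p$-very ampleness in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ein and Lazarsfeld proved the gonality conjecture by showing that a line bundle $B$ on a curve $X$ is $p$-very ample exactly when $K_{p,1}(X,B;L)=0$ for $L\gg0$. With Yang, they asked whether this extends to higher dimensions. We answer the question for every dimension $d$ and every $p$. The equivalence holds on all smooth surfaces. For $d\ge3$ it holds precisely when $p\le1$, or $p=2$ and $d\le4$. The surface case follows from a vanishing theorem for dual tautological bundles, which we prove using nested Hilbert schemes.

## 1. Introduction

We work over $\mathbb C$. Let $X$ be a smooth projective variety, and let $B$ and $L$ be line bundles on $X$. The group $K_{p,1}(X,B;L)$ of weight-one syzygies is the middle cohomology of

$$H^0(B)\otimes{\wedge}^{p+1}H^0(L)\to H^0(B\otimes L)\otimes{\wedge}^{p}H^0(L)\to H^0(B\otimes L^2)\otimes{\wedge}^{p-1}H^0(L).\tag{1}$$

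We write $L\gg0$ for $L=L_0\otimes H^m$, where $L_0$ is arbitrary, $H$ is ample and $m\gg0$. The bundle $B$ is *$p$-very ample* if $H^0(B)\to H^0(B|_\zeta)$ is surjective for every subscheme $\zeta$ of length $p+1$.

### Previous results

Ein and Lazarsfeld [EL1] proved that on a curve

$$K_{p,1}(X,B;L)=0\ \text{ for } L\gg0\quad\Longleftrightarrow\quad B\text{ is $p$-very ample}.\tag{$*$}$$

The case $B=\omega_X$ is the gonality conjecture of Green and Lazarsfeld. The problem of extending $(*)$ to higher dimensions was posed in [ELY, Remark 2.2] and [EL2, Problem 4.12]. To our knowledge, the best previous results are the following.

* Ein, Lazarsfeld and Yang [ELY, Theorem A] proved the vanishing when $B$ is $p$-jet very ample. This condition agrees with $p$-very ampleness for $p\le1$, but it is stronger for $p\ge2$.
* Agostini [A, Theorem A] proved the implication $\Rightarrow$ in all cases.
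* Agostini [A, Theorem B] proved the implication $\Leftarrow$ on surfaces for $p\le3$.

The remaining cases were $p\ge4$ on surfaces, and $p\ge2$ in each dimension at least three.

### New results

**Theorem A.** *Let $d\ge1$ and $p\ge0$. The equivalence $(*)$ holds for every smooth projective variety $X$ of dimension $d$ and every line bundle $B$ on $X$ if and only if*

$$d\le2,\qquad\text{or}\qquad p\le1,\qquad\text{or}\qquad p=2\text{ and }d\le4.$$

*For every other pair $(d,p)$ there is a smooth complete intersection $X\subset\mathbb P^r$ of dimension $d$ such that $\mathcal O_X(1)$ is $p$-very ample and $K_{p,1}(X,\mathcal O_X(1);L)\ne0$ for all $L\gg0$.*

For a smooth surface $X$, let $\mu:X^{[n]}\to X^{(n)}$ be the Hilbert–Chow morphism. Let $T=T_n$ be the tautological bundle on $X^{[n]}$, with fibre $H^0(\mathcal O_\zeta)$ at $\zeta$. The surface case of Theorem A rests on the following result.

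**Theorem B.** *For every smooth quasi-projective surface and all $n,k\ge1$,*

$$R^i\mu_*\big((T^\vee)^{\otimes k}\big)=0\qquad\text{for } i\ge k.$$

If $X$ is a projective surface with $H^1(\mathcal O_X)=0$, Green's duality theorem [G, Theorem 2.c.6] gives $K_{p,1}(X,\omega_X;L)^*\cong K_{h^0(L)-3-p,\,2}(X,\mathcal O_X;L)$ for $L\gg0$. We therefore obtain the analogue of the gonality theorem for regular surfaces.

**Corollary C.** *Let $X$ be a smooth projective surface with $H^1(\mathcal O_X)=0$, and let $p\ge0$. Then $K_{h^0(L)-3-p,\,2}(X,\mathcal O_X;L)=0$ for $L\gg0$ if and only if $\omega_X$ is $p$-very ample.*

### Method

Ryan and Yang [RY] study the nested Hilbert scheme $X^{[n,n-1]}$ through its two projections and its description as a blow-up of $X^{[n-1]}\times X$. They use it to turn a syzygy problem into a vanishing problem, and they observe that Kawamata–Viehweg vanishing is too weak for higher syzygies.

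We use the same blow-up to link all the Hilbert schemes $X^{[m]}$, $m\le n$, in one complex. A depth argument shows that this complex is exact for $n>k$. This reduces Theorem B to the range $n\le k$, where it holds for dimension reasons. The passage from Theorem B to syzygies follows Agostini, who builds on ideas of Voisin and Ein–Lazarsfeld.

The counterexamples come from finite algebras. The obstruction is detected by a top local cohomology module, so examples can be multiplied. Six basic constructions then cover all cases.

Whenever we discuss $K_{p,1}$, we put $n=p+1$. Tensor and exterior powers of algebras are taken over $\mathbb C$.

## 2. A local criterion

For a commutative $\mathbb C$-algebra $R$, define $\delta$ on $R\otimes\wedge^\bullet R$ by

$$\delta(b\otimes f_0\wedge\dots\wedge f_j)=\sum_i(-1)^i\,bf_i\otimes f_0\wedge\dots\wedge\widehat{f_i}\wedge\dots\wedge f_j .$$

This complex is exact, since wedging with $1$ is a contracting homotopy. For a subspace $V\subset R$, put

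$$Q_n(R,V)=\frac{R\otimes\wedge^nR}{V\otimes\wedge^nR+\delta(R\otimes\wedge^{n+1}R)}.$$

A surjection of algebras $R\to R'$ that maps $V$ into $V'$ induces a surjection $Q_n(R,V)\to Q_n(R',V')$.

Identify $\wedge^nR$ with the alternating functions in $R^{\otimes n}$ by sending $f_1\wedge\dots\wedge f_n$ to $[f_1,\dots,f_n]=\det(f_i(x_j))$. Let $R$ act on $R^{\otimes n}$ through the first variable. Laplace expansion gives $\delta(b\otimes w)=b(x_1)w$. By exactness,

$$Q_n(R,V)\cong (R\cdot{\wedge}^nR)/(V\cdot{\wedge}^nR).\tag{2}$$

This is a module over $A_n=(R^{\otimes n})^{\mathfrak S_n}$. The next lemma is a form of the criteria in [ELY] and [A].

**Lemma 2.1.** *Let $U=\operatorname{Spec}R$ range over the affine open subsets of $X$ with a trivialization of $B$. If all the modules $Q_n(R,H^0(B))$ vanish, then $K_{p,1}(X,B;L)=0$ for $L\gg0$. Otherwise $K_{p,1}(X,B;L)\neq0$ for $L\gg0$.*

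*Proof.* On $X^{(n)}$, let $\mathcal F_0$ be the tensor product of $H^0(B)$ with the alternating part of the direct image of $\mathcal O_{X^n}$. For $q=1,2$, push $B\boxtimes\mathcal O$ forward along

$$X\times X^{n-q}\to X^{(n)},\qquad (x,y_1,\dots,y_{n-q})\mapsto qx+\textstyle\sum y_i,$$

and let $\mathcal F_q$ be the $\mathfrak S_{n-q}$-alternating part. Put $\mathcal F_2=0$ if $n=1$. Multiplication in the first variable, followed by restriction to $x_1=x_2$, gives a complex $\mathcal F_0\to\mathcal F_1\to\mathcal F_2$. Let $\mathcal Q$ be its middle cohomology.

Let $L^{(n)}$ be the descent of $L^{\boxtimes n}$ to $X^{(n)}$. Then $H^0(\mathcal F_\bullet\otimes L^{(n)})$ is the complex (1). Since $H^{(n)}$ is ample, Serre's theorems show that for $L\gg0$ we have $K_{p,1}(X,B;L)=H^0(\mathcal Q\otimes L^{(n)})$, and that this group vanishes exactly when $\mathcal Q=0$.

The affine sets $U^{(n)}$ cover $X^{(n)}$, and exactness of $\delta$ gives $\mathcal Q(U^{(n)})=Q_n(R,H^0(B))$. ∎

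## 3. Surfaces

Étale locally on $X^{(n)}$, the pair $(X^{[n]},T)$ is isomorphic to the corresponding pair for $\mathbb A^2$. So it suffices to prove Theorem B for the plane. In §§3.1–3.3 let $X=\mathbb A^2$ and $R=\mathbb C[x,y]$. We use three known results.

* **(H1)** The scheme $X^{[n]}$ is smooth and irreducible of dimension $2n$, with trivial canonical bundle. The ring $A_n$ is Gorenstein with trivial canonical module, and it has rational singularities. The map $\mu$ is projective and birational, with fibres of dimension at most $n-1$. (These facts are classical; see [F] and [Br] for smoothness and the fibre dimension.)
* **(H2)** $H^i(X^{[n]},T^{\otimes k})=0$ for $i>0$ and $k\ge0$. This is Haiman's theorem [H, Theorem 2.1], applied to the trivial summand of the Procesi bundle.
* **(H3)** The nested Hilbert scheme $X^{[n,n-1]}$ is smooth and irreducible. Denote its projections to $X^{[n]}$ and $X^{[n-1]}$ by $\mathrm{pr}_a$ and $\mathrm{pr}_b$, and the residual point by $\mathrm{res}$. Then $(\mathrm{pr}_b,\mathrm{res})$ is the blow-up of $X^{[n-1]}\times X$ along the universal family ([Ch], [ES]; see [RY, §3]).

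### 3.1. A complex linking the Hilbert schemes

For a finite set $I$, put $M_I(n)=H^0(X^{[n]},T^{\otimes I})$. Thus $M_\emptyset(n)=A_n$, and $M_I(0)=0$ if $I\ne\emptyset$.

Write $[n]=\{1,\dots,n\}$. On ordered configurations of distinct points, $T$ pulls back to $\mathcal O^n$. A section $s\in M_I(n)$ is therefore determined by an equivariant family of functions $(s_f)$, indexed by the maps $f:I\to[n]$. Each $s_f$ lies in $R^{\otimes n}$, because the diagonals have codimension two.

On $X^{[n,n-1]}$ there is a restriction map $\mathrm{pr}_a^*T_n\to\mathrm{pr}_b^*T_{n-1}$. By (H3), $(\mathrm{pr}_b,\mathrm{res})_*\mathcal O=\mathcal O$. We obtain a map

$$\partial:M_I(n)\to H^0\big(X^{[n,n-1]},\mathrm{pr}_b^*T_{n-1}^{\otimes I}\big)=M_I(n-1)\otimes R .$$

It keeps the components $s_f$ with $n\notin f(I)$ and discards the others.

Now consider the complex

$$\Big(R^{\otimes n}\otimes\bigoplus_{f:I\to[n]}{\wedge}^\bullet\,\mathbb C^{[n]\setminus f(I)}\Big)^{\mathfrak S_n},$$

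whose differential on the summand $f$ is wedging with $\sum_{i\notin f(I)}e_i$. An element of degree $j$ is an invariant family $(s_{f,J})$, where $J\subset[n]$, $|J|=j$ and $f(I)\cap J=\emptyset$.

Let $C_I^j(n)$ consist of the elements such that, for every $J$, the family $(s_{f,J})_f$ lies in $M_I(n-j)\otimes R^{\otimes j}$. Here the first factor involves the points outside $J$, and the second involves the points in $J$.

The $J$-component of $ds$ is a signed sum over $i\in J$. The $i$-th term is obtained by applying $\partial$, with residual point $x_i$, to the $(J\setminus\{i\})$-component of $s$. Hence $C_I^\bullet(n)$ is a subcomplex. Its terms are the finitely generated $A_n$-modules

$$C_I^j(n)\cong M_I(n-j)\otimes{\wedge}^jR .\tag{3}$$

Up to a nonzero scalar, its differential is $\partial\otimes1$ followed by the wedge product.

Consider the proper map $g_j:X^{[n-j]}\times X^j\to X^{(n)}$ that adds cycles. Then $C^j_I(n)$ is the $\mathfrak S_j$-alternating summand of $g_{j*}(T^{\otimes I}\boxtimes\mathcal O)$. By (H1), (H2) and Grothendieck duality for $g_j$,

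$$\operatorname{Ext}^i_{A_n}\big(M_I(n-j)\otimes R^{\otimes j},A_n\big)\cong H^i\big(X^{[n-j]},(T^\vee)^{\otimes I}\big)\otimes R^{\otimes j}.\tag{4}$$

**Lemma 3.1.** *Let $n=n_1+n_2$. Let $\Omega\subset X^{(n_1)}\times X^{(n_2)}$ be the open set of pairs with disjoint supports, and let $\sigma:\Omega\to X^{(n)}$ be the étale addition map. On $\Omega$ there is an isomorphism of complexes*

$$\sigma^*C^\bullet_I(n)\cong\bigoplus_{I=I_1\sqcup I_2}C^\bullet_{I_1}(n_1)\boxtimes C^\bullet_{I_2}(n_2).$$

*Proof.* The base change of $X^{[n-j]}\times X^j$ along $\sigma$ is a disjoint union indexed by the decompositions $[j]=J_1\sqcup J_2$ with $|J_\nu|\le n_\nu$. Each piece is the preimage of $\Omega$ in

$$\big(X^{[n_1-|J_1|]}\times X^{J_1}\big)\times\big(X^{[n_2-|J_2|]}\times X^{J_2}\big).$$

On this piece, $T$ is the direct sum of the two tautological bundles. Expand its tensor power, apply flat base change and the Künneth formula, and take alternating parts. This identifies the terms of the two complexes.

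The terms are torsion-free, so it suffices to compare the differentials over reduced cycles. There the terms are vector bundles, and the fibre of $C_I^\bullet(n)$ at a set $Z$ of $n$ points is $\bigoplus_{f:I\to Z}\wedge^\bullet\mathbb C^{Z\setminus f(I)}$. For $Z=Z_1\sqcup Z_2$ and $I_\nu=f^{-1}(Z_\nu)$, our identification is

$${\wedge}^\bullet\mathbb C^{Z\setminus f(I)}={\wedge}^\bullet\mathbb C^{Z_1\setminus f(I_1)}\otimes{\wedge}^\bullet\mathbb C^{Z_2\setminus f(I_2)}.$$

This respects the differentials. ∎

### 3.2. Exactness

We use the acyclicity lemma of Peskine and Szpiro [PS], in the following form. Let $0\to F_s\to\dots\to F_0$ be a complex of finitely generated modules over a Noetherian local ring. If $\operatorname{depth}F_i\ge i$ for all $i$ and the homology has finite length, then $H_i(F)=0$ for $i>0$.

**Proposition 3.2.** *If $n>|I|$, then $C^\bullet_I(n)$ is exact.*

*Proof.* Suppose first that $I=\emptyset$. The terms are $\operatorname{Sym}^{n-j}R\otimes\wedge^jR$. Up to nonzero scalars, the complex is the degree $n$ part of the de Rham complex of the polynomial ring $\operatorname{Sym}R$. It is exact because $n>0$.

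Now let $I\ne\emptyset$, so that $n\ge2$ and $C^n_I(n)=0$. We use induction on $n$. In each summand in Lemma 3.1 with $n_1,n_2\ge1$, we have $n_\nu>|I_\nu|$ for some $\nu$. That summand is therefore exact. It follows that the cohomology of $C_I^\bullet(n)$ is supported on the small diagonal $\Delta=\{nx:x\in X\}$.

Translations of $\mathbb A^2$ act on the complex, and they act transitively on $\Delta$. So it suffices to prove exactness at the generic point $\eta$ of $\Delta$. The local ring at $\eta$ is Gorenstein of dimension $2n-2$.

Let $0\le j\le n-1$. By (4) and the fibre dimension bound in (H1), $\operatorname{Ext}^i_{A_n}(C^j_I(n),A_n)=0$ for $i>n-j-1$. Local duality gives

$$\operatorname{depth}C^j_I(n)_\eta\ge(2n-2)-(n-j-1)\ge n-1 .$$

Apply the acyclicity lemma with $F_i=C_I^{n-1-i}(n)_\eta$. It shows that the complex is exact in degrees $j\le n-2$.

It remains to prove that the last differential

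$$M_I(2)\otimes{\wedge}^{n-2}R\to M_I(1)\otimes{\wedge}^{n-1}R=R\otimes{\wedge}^{n-1}R$$

is surjective. For this it suffices that $\partial:M_I(2)\to R\otimes R$ be surjective. Its image is an $A_2$-submodule. For $a\in R$, the image contains $a\otimes1$, which comes from the section $a\otimes1\otimes\dots\otimes1$ of $T^{\otimes I}$. These elements generate $R\otimes R$ over $A_2$, since

$$a\otimes b=(b\otimes1+1\otimes b)(a\otimes1)-ab\otimes1 .\qquad ∎$$

### 3.3. Proof of Theorem B

Fix $I$ with $|I|=k\ge1$. We prove by induction on $n$ that $H^i(X^{[n]},(T^\vee)^{\otimes k})=0$ for $i\ge k$. If $n\le k$, this follows from the fibre dimension bound, since $X^{(n)}$ is affine.

Let $n>k$. Consider the class of $A_n$-modules $M$ with $\operatorname{Ext}^i_{A_n}(M,A_n)=0$ for all $i\ge k$. It is closed under taking kernels of surjections. By (4) and induction, it contains $C^j_I(n)$ for every $j\ge1$. The sequence

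$$0\to M_I(n)\to C^1_I(n)\to\dots\to C^{n-1}_I(n)\to0$$

is exact by Proposition 3.2. Working from the right, we see that the class contains $M_I(n)$. Now apply (4) with $j=0$. ∎

### 3.4. Proof of Theorem A for surfaces

Let $B$ be $p$-very ample on a smooth projective surface. Put $V=H^0(B)$, and let $U=\operatorname{Spec}R$ be as in Lemma 2.1. On $U^{[n]}$ the evaluation map $V\otimes\mathcal O\to T$ is surjective. Its Buchsbaum–Rim complex [E, §A2.6] is therefore exact. After twisting by $\det T$, it reads

$$\cdots\to{\wedge}^{n+1+i}V\otimes \operatorname{Sym}^iT^\vee\to\cdots\to{\wedge}^{n+1}V\otimes\mathcal O\to V\otimes\det T\to T\otimes\det T\to0 .$$

We have $H^{i+1}(U^{[n]},\operatorname{Sym}^iT^\vee)=0$ for all $i\ge0$. For $i\ge1$ this follows from Theorem B, and for $i=0$ from the rational singularities of $U^{(n)}$. Hence

$$V\otimes H^0(U^{[n]},\det T)\to H^0(U^{[n]},T\otimes\det T)$$

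is surjective.

Given $b\in R$ and $w\in\wedge^nR$, write the corresponding section of $T\otimes\det T$ as $\sum v_i\otimes s_i$, with $v_i\in V$ and $s_i\in H^0(\det T)$. Pull back to ordered configurations of distinct points. Each $s_i$ becomes an alternating function, which extends to $U^n$ and so lies in $\wedge^nR$. The first component of our identity is $b(x_1)w=\sum v_i(x_1)s_i$. By (2), $Q_n(R,V)=0$.

Lemma 2.1 gives the implication $\Leftarrow$ in $(*)$. The converse is [A, Theorem A]. ∎

## 4. The case $p=2$, $d\le4$

**Proposition 4.1.** *If $d=\dim X\le4$ and $B$ is $2$-very ample, then $K_{2,1}(X,B;L)=0$ for $L\gg0$.*

*Proof.* Take $R$ as in Lemma 2.1, and put $V=H^0(B)$ and $W=R\cdot\wedge^3R$. Let $\mathfrak n\subset A_3$ be the maximal ideal of a cycle $y_1+y_2+y_3$. By (2) and Nakayama's lemma, it suffices to show that $V\cdot\wedge^3R$ surjects onto $\overline W=W/\mathfrak nW$.

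For $f\in R$, the function $f(x_1)$ is a root of the polynomial $\prod_j(t-f(x_j))\in A_3[t]$. So $\prod_j(f-f(y_j))$ annihilates $\overline W$. These elements generate the ideal $\mathfrak a=\mathfrak m_{y_1}\mathfrak m_{y_2}\mathfrak m_{y_3}$. One checks this locally, using that $\mathfrak m^k$ is generated by $k$-th powers of general elements of $\mathfrak m$.

If the $y_j$ are not all equal, every functional on $R/\mathfrak a$ factors through a subscheme of length $3$. Then $V$ surjects onto $R/\mathfrak a$, and we are done.

Suppose the $y_j$ are all equal. The question depends only on the completed local ring. We may therefore take $R=\mathbb C[t_1,\dots,t_d]$ with its standard grading, $y_j=0$, and $V\subset R/\mathfrak m^3$.

The space $V$ surjects onto $R/\mathfrak m^2$, so its space of lowest-degree forms is $\mathbb C\oplus R_1\oplus V_2$, where $V_2=V\cap R_2$. It suffices to prove the assertion for this graded space.

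The quadrics in $V_2$ have no common zero $\ell\ne0$. Otherwise $V$ would be annihilated by a functional $f\mapsto(\partial_\ell^2f+\partial_vf+cf)(0)$, and such a functional factors through a subscheme of length $3$. Thus $V_2$ contains a regular sequence of $d$ quadrics. Since $d\le4$, it follows that

$$V_2R_3=R_5.\tag{5}$$

We next find generators of $\wedge^3R$ modulo $\mathfrak n$. Put $\tau(f)=\sum_jf(x_j)$. Cramer's rule, summed over the three variables, gives

$$3[f,g,h]=\tau(f)[1,g,h]+\tau(g)[f,1,h]+\tau(h)[f,g,1].$$

Hence $[f,g,h]\equiv0$ for $f,g,h\in\mathfrak m$. Expanding $\tau(h)[1,f,g]$ then gives

$$[1,hf,g]\equiv-[1,f,hg]\qquad(f,g,h\in\mathfrak m).$$

The cubic equation used above also shows that a bracket with an entry in $\mathfrak m^3$ is $\equiv0$. So $\wedge^3R/\mathfrak n\wedge^3R$ is spanned by the classes $[1,a,b]$ and $[1,a,bc]$ with $a,b,c\in R_1$. Moreover, the second class is symmetric in $a,b,c$.

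Let $W'$ be the quotient of $\overline W$ by the image of $(\mathbb C\oplus R_1)\cdot\wedge^3R$. Let $q,q'\in R_2$. Applying $\delta^2=0$ to $1\wedge a\wedge b\wedge q$ and to $1\wedge a\wedge q\wedge q'$ gives the following relations in $W'$:

$$q\,[1,a,b]=0,\qquad q\,[1,a,q']=q'\,[1,a,q].$$

Thus $W'$ is spanned by the elements $a_1a_2[1,a_3,a_4a_5]$ with $a_i\in R_1$. This expression is invariant under $(12)$, under $(14)(25)$, and under all permutations of $\{3,4,5\}$. These generate $\mathfrak S_5$, so the expression defines a surjection $R_5\to W'$. By (5), $V_2\cdot\wedge^3R$ surjects onto $W'$. ∎

## 5. An obstruction on finite algebras

Let $\Gamma$ be a finite-dimensional commutative algebra. The *rank* of $\phi\in\Gamma^*$ is the dimension of the submodule $\Gamma\phi$. Let $\Sigma_n(\Gamma)$ be the closed cone of functionals of rank at most $n$. These are the functionals that factor through a quotient algebra of dimension at most $n$. So a subspace $V\subset\Gamma$ surjects onto all such quotients exactly when $V^\perp\cap\Sigma_n(\Gamma)=0$. Subspaces of this kind are used in [BJJM] to construct $k$-regular maps.

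Let $S=\operatorname{Sym}\Gamma$ be the coordinate ring of $\Gamma^*$. Define the graded $S$-module

$$\mathcal N_n(\Gamma)=(S\otimes{\wedge}^n\Gamma)\big/\,S\cdot\delta(\Gamma\otimes{\wedge}^{n+1}\Gamma).$$

Its generators have degree $0$, and its relations lie in $S_1\otimes\wedge^n\Gamma$. By construction,

$$\big(\mathcal N_n(\Gamma)/V\mathcal N_n(\Gamma)\big)_1=Q_n(\Gamma,V).\tag{6}$$

The dual of the fibre of $\mathcal N_n(\Gamma)$ at $\phi$ is

$$\{w\in{\wedge}^n\Gamma^*:\ \psi\wedge w=0\text{ for all }\psi\in\Gamma\phi\}.\tag{7}$$

In particular, $\mathcal N_n(\Gamma)$ is supported on $\Sigma_n(\Gamma)$.

**Definition.** The algebra $\Gamma$ *has type $(n,N,\epsilon)$* if $\mathcal N_n(\Gamma)$ has a graded quotient $M$ of Krull dimension $N$ such that $H^N_{S_+}(M)_j\ne0$ for some $j\ge\epsilon-N$. An algebra may have several types.

**Lemma 5.1.** *Suppose $\Gamma$ has type $(n,N,\epsilon)$, with $\epsilon\ge1$ and $\dim\Sigma_n(\Gamma)\le N$. Then a general $N$-dimensional subspace $V\subset\Gamma$ satisfies $V^\perp\cap\Sigma_n(\Gamma)=0$ and $Q_n(\Gamma,V)\ne0$.*

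*Proof.* The first assertion is a dimension count. It implies that $M$ is finite over $\operatorname{Sym}V$.

Suppose $Q_n(\Gamma,V)=0$. By (6), the module $M/VM$ vanishes in degree $1$. It is generated in degree $0$, so it vanishes in all positive degrees. Thus $M$ is a quotient of $M_0\otimes\operatorname{Sym}V$. Top local cohomology is right exact, so $H^N_{S_+}(M)$ lives in degrees at most $-N$. This contradicts $\epsilon\ge1$. ∎

**Lemma 5.2.** *If $\Gamma$ has type $(n,N,\epsilon)$ and $\Gamma'$ has type $(n',N',\epsilon')$, then $\Gamma\times\Gamma'$ has type $(n+n',N+N',\epsilon+\epsilon')$.*

*Proof.* The projection $\wedge^{n+n'}(\Gamma\oplus\Gamma')\to\wedge^n\Gamma\otimes\wedge^{n'}\Gamma'$ induces a surjection

$$\mathcal N_{n+n'}(\Gamma\times\Gamma')\to\mathcal N_n(\Gamma)\otimes_{\mathbb C}\mathcal N_{n'}(\Gamma').$$

To see this, take a relation $\delta(b\otimes f_0\wedge\dots\wedge f_{n+n'})$ in which every entry lies in one factor, say with $b\in\Gamma$. Its projection is zero unless exactly $n+1$ of the $f_i$ lie in $\Gamma$. In that case the projection is a relation of $\mathcal N_n(\Gamma)$ tensored with an element of $\wedge^{n'}\Gamma'$.

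So $M\otimes M'$ is a quotient of $\mathcal N_{n+n'}(\Gamma\times\Gamma')$. The Künneth formula for Čech complexes shows that its top local cohomology is $H^N(M)\otimes H^{N'}(M')$. ∎

The next lemma computes types from families. Let $Y$ be a smooth projective variety. Let $\mathcal A,\mathcal B,\mathcal V$ be subbundles of $\Gamma^*\otimes\mathcal O_Y$ of ranks $a,b,r$, and assume:

1. The fibres $\mathcal A_y$ and $\mathcal B_y$ are $\Gamma$-submodules, and $\mathcal A_y^\perp\cdot\mathcal V_y\subset\mathcal B_y$.
2. The total space $\mathbf V$ of $\mathcal V$ maps birationally onto its image $\Sigma\subset\Gamma^*$, and a general point of $\Sigma$ has rank $a+b$.

Put $\mathcal L=\det\mathcal A\otimes\det\mathcal B^\vee$ and $\kappa=\omega_Y\otimes\det\mathcal V^\vee\otimes\mathcal L^{-1}$.

**Lemma 5.3.** *If $H^0(Y,\kappa\otimes\operatorname{Sym}^j\mathcal V^\vee)\neq0$, then $\Gamma$ has type*

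$$(a+b,\ \dim Y+r,\ \dim Y-a-j).$$

*Proof.* Denote this triple by $(n,N,\epsilon)$. At a point $(y,\phi)\in\mathbf V$, choose a basis $\beta_1,\dots,\beta_b$ of $\mathcal B_y$. Choose lifts $f_1,\dots,f_a\in\Gamma$ of a basis of $\Gamma/\mathcal A_y^\perp=\mathcal A_y^*$. Set

$$w=\beta_1\wedge\dots\wedge\beta_b\wedge f_1\phi\wedge\dots\wedge f_a\phi.\tag{8}$$

By condition 1, $w$ does not depend on the lifts. It defines a section of $\wedge^n\Gamma^*\otimes\mathcal L$ on $\mathbf V$, homogeneous of degree $a$ along the fibres.

The span of the factors in (8) contains $\Gamma\phi$. Hence $w$ satisfies (7), and $w\ne0$ wherever $\phi$ has rank $n$. So $w$ defines a nonzero map $\mathcal N_n(\Gamma)\to H^0(\mathbf V,\mathcal L)$. Let $M$ be its image.

The canonical bundle of $\mathbf V$ is the pullback of $\omega_Y\otimes\det\mathcal V^\vee$. Multiplication by the given section therefore embeds $M$ in $\Omega=H^0(\mathbf V,\omega_{\mathbf V})$. Grade $\Omega$ by the scaling action on $\mathbf V$. Then $M_0$ lands in weight $a+j+r$. Since $\mathbf V\to\Sigma$ is proper and birational, both $M$ and $\Omega$ are finite torsion-free $\mathbb C[\Sigma]$-modules of rank one. Thus $\dim M=N$, and $\Omega/M$ is torsion.

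Choose a finite linear projection $\Sigma\to\mathbb A^N$. The composite $\mathbf V\to\mathbb A^N$ is proper and generically finite, so there is a trace map

$$\Omega\to H^0(\omega_{\mathbb A^N})=\mathbb C[\mathbb A^N](-N).$$

This map is $\mathbb C[\mathbb A^N]$-linear and preserves weights. It is nonzero, because on pulled-back forms it is multiplication by the degree. As $\Omega/M$ is torsion, its restriction to $M$ is nonzero.

We obtain a nonzero homomorphism $M\to\mathbb C[\mathbb A^N]$ of degree $a+j+r-N=-\epsilon$. Graded local duality gives $H^N_{S_+}(M)_{\epsilon-N}\neq0$. ∎

## 6. Six constructions

Let $E$ be a vector space of dimension $e$, and let $P=\operatorname{Sym}E$. Put $\Gamma_k=\operatorname{Sym}(E^*)/\mathfrak m^{k+1}$. Then $\Gamma_k^*=P_{\le k}$, and $\Gamma_k$ acts on it by differentiation.

**Proposition 6.1.** *The following types occur.*

| Name | $e$ | Algebra | Type $(n,N,\epsilon)$ |
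|---|---|---|---|
| $\mathsf Q$ | $3$ or $5$ | $\Gamma_2$ | $(3,\ 2e+1,\ (e-3)/2)$ |
| $\mathsf C_4$ | $3$ | $\Gamma_3$ | $(4,10,1)$ |
| $\mathsf C_5$ | $3$ | $\Gamma_4$ | $(5,13,1)$ |
| $\mathsf C_6$ | $3$ | $\Gamma_5$ | $(6,16,1)$ |
| $\mathsf D_5$ | $3$ | $\Gamma_3$ | $(5,12,0)$ |
| $\mathsf D_6$ | $3$ | $\Gamma_3$ | $(6,15,-1)$ |

*Proof.* We write classes of line bundles additively. Let $\mathbb P(E)$ be the space of lines $\langle\ell\rangle\subset E$. Let $\Lambda$ be its tautological line bundle, and put $\alpha=c_1(\Lambda^\vee)$.

**Construction $\mathsf Q$.** Take $Y=\mathbb P(E)$ and

$$\mathcal A=\langle1\rangle,\qquad\mathcal B=\langle1,\ell\rangle,\qquad\mathcal V=P_{\le1}\oplus\langle\ell^2\rangle .$$

Conditions 1 and 2 are immediate, and $\kappa=(1-e)\alpha$. The bundle $\mathcal V^\vee$ contains a line bundle of class $2\alpha$. So Lemma 5.3 applies with $j=(e-1)/2$.

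From now on $e=3$.

**Construction $\mathsf C_4$.** Take $Y=\mathbb P(E)$, $\mathcal A=\mathcal B=\langle1,\ell\rangle$, and

$$\mathcal V_4=P_{\le1}\oplus\ell E\oplus\langle\ell^3\rangle .$$

This bundle has rank $8$, and $c_1(\mathcal V_4^\vee)=6\alpha$. Write its elements as $\phi=t\ell^3+\ell m+v$, with $m\in E$ and $v\in P_{\le1}$.

The ideal $\mathcal A^\perp$ is generated by $\ell^\perp\subset E^*$ and $\mathfrak m^2$. Both send $\phi$ into $\langle1,\ell\rangle$, which gives condition 1. If $t\ne0$, then $\phi$ has rank $4$ and determines $\langle\ell\rangle$, which gives condition 2.

Lemma 5.3 alone would give $\epsilon=0$. We improve this for the module $M$ constructed in its proof. The ring of functions on $\mathbf V$ is

$$\widetilde S=\mathbb C[\ell,m,t,v]^{\mathbb C^*},$$

where the weights are $1,-1,-3,0$. We grade it by the degree in $(m,t,v)$. It is finite over $S$, and it is Cohen–Macaulay of dimension $10$ by Hochster's theorem on torus invariants [Ho].

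Set $t=0$ and then average over the involution $\ell\leftrightarrow m$. Since $\ell m+v$ is invariant under this involution, we get an $S$-linear surjection

$$\rho:\widetilde S\to D=\mathbb C[\ell,m,v]^{O(2)} .$$

By the fundamental theorems of invariant theory for $O(2)$, the ring $D$ is the coordinate ring of

$$\{q+v:\ q\in\operatorname{Sym}^2E,\ \det q=0,\ v\in P_{\le1}\}.$$

This is a cubic hypersurface in $\mathbb A^{10}$, so $H^9_{S_+}(D)_{-7}\neq0$. Put $S'=\ker\rho$. Since $H^9_{S_+}(\widetilde S)=0$, we conclude that $H^{10}_{S_+}(S')_{-7}\ne0$.

In (8), take $f_1=1$ and $f_2=z\in E^*$ with $z(\ell)=1$. This gives

$$w=1\wedge\ell\wedge\phi\wedge(3t\ell^2+m).$$

At $t=0$, this changes sign under $\ell\leftrightarrow m$. Its coordinates therefore lie in $S'_2$, and so $M\subset S'(2)$. Both modules have rank one on $\Sigma$, so the quotient has dimension less than $10$. Hence $H^{10}_{S_+}(M)$ surjects onto $H^{10}_{S_+}(S'(2))$, which is nonzero in degree $-9$. This gives type $(4,10,1)$.

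**A common base for $\mathsf C_5$, $\mathsf D_5$ and $\mathsf C_6$.** Let $Y$ be the bundle of lines in $\Lambda^{\otimes 2}\oplus E/\Lambda$ over $\mathbb P(E)$. It is a smooth fourfold. Write a generator of its tautological line bundle $\mathcal G$ as $(\lambda\ell^2,m)$, with $m$ defined modulo $\ell$. Put $g=c_1(\mathcal G^\vee)$. The relative Euler sequence gives

$$K_Y=-2\alpha-3g .$$

Put $\theta=\lambda\ell^2/2+m$ and $\mathcal B=\langle1,\ell,\theta\rangle$. This is a bundle of submodules. The class $c_1(\mathcal B^\vee)=\alpha+g$ is globally generated.

The inclusion in condition 1 is a closed condition, so we may check it where $\lambda\ne0$. For those checks we normalize $\lambda=1$, choose $z\in E^*$ with $z(\ell)=1$, and choose the representative $m$ with $z(m)=0$. The letter $u$ denotes an element of $\ell^\perp\subset E^*$.

**Construction $\mathsf C_5$.** Take $\mathcal A=\langle1,\ell\rangle$ and $\mathcal V_5=\mathcal V_4+\langle\psi\rangle$, where

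$$\psi=\lambda^2\ell^4/24+\lambda\ell^2m/2+m^2/2 .$$

Modulo $\mathcal V_4$, the element $\psi$ is independent of the representative $m$ and is nowhere zero. So $\mathcal V_5$ is a subbundle of rank $9$, with $\mathcal V_5/\mathcal V_4\cong\mathcal G^{\otimes2}$.

The ideal $\mathcal A^\perp$ is generated by $z^2$ and the elements $u$. We have $u\psi=u(m)\theta$ and $z^2\psi=\theta$. This proves condition 1, which bounds the rank by $5$.

A general $\phi\in\mathcal V_5$ has degree $4$. So it has rank exactly $5$, and its module of derivatives has one basis element in each degree. The elements of degree at most $2$ in this module form $\mathcal B_y$, and $\mathcal B_y$ determines $y$ when $\lambda\neq0$. This proves condition 2. Finally,

$$\kappa=(-2\alpha-3g)+(6\alpha+2g)-g=4\alpha-2g .$$

Since $\mathcal V_5^\vee$ contains a line bundle of class $2g$, Lemma 5.3 applies with $j=1$. It gives type $(5,13,1)$.

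**Construction $\mathsf D_5$.** Restrict the data of $\mathsf C_5$ to the threefold $Y'=\{\lambda=0\}=\mathbb P(E/\Lambda)$. There $\mathcal V_5\subset P_{\le3}$. A general element has the form $t\ell^3+\ell m'+sm^2+v$. It has rank $5$, and it determines both $\langle\ell\rangle$ and $\langle\ell,m\rangle$. So both conditions hold.

We have $K_{Y'}=-4\alpha-2g$, and hence $\kappa=2\alpha-g$. The class $\kappa+2g=\alpha+(\alpha+g)$ is globally generated. Lemma 5.3 with $j=1$ gives type $(5,12,0)$.

**Construction $\mathsf C_6$.** On $Y$ take $\mathcal A=\mathcal B$ and $\mathcal V_6=\mathcal V_4+\theta E+\langle\psi_1,\psi_2\rangle$, where

$$\psi_1=\lambda\ell^4/6+\ell^2m,\qquad\psi_2=\lambda^2\ell^5/60+\lambda\ell^3m/3+\ell m^2 .$$

Note that $\theta\ell\in\mathcal V_4$. Replacing $m$ by $m+c\ell$ adds $c\ell^3$ to $\psi_1$, and adds $2c\psi_1+c^2\ell^3$ to $\psi_2$. So $\mathcal V_6$ is well defined.

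The four new generators are independent modulo $\mathcal V_4$. For $\lambda\ne0$, this is seen from their leading forms. For $\lambda=0$, they are a basis of $m\cdot(E/\Lambda)$ together with $\ell^2m$ and $\ell m^2$. Thus $\mathcal V_6$ is a subbundle of rank $12$, and $\mathcal V_6/\mathcal V_4$ has a filtration with quotients

$$\mathcal G\otimes E/\Lambda,\qquad\Lambda^{\otimes2}\otimes\mathcal G,\qquad\Lambda\otimes\mathcal G^{\otimes2}.$$

It follows that $c_1(\mathcal V_6^\vee)=8\alpha+5g$. Hence $\kappa=6\alpha+2g$, which is globally generated.

The ideal $\mathcal B^\perp$ is generated by $z^3$ and the operators $D_u=u-u(m)z^2$. It sends $\mathcal V_4$ into $\langle1,\ell\rangle$. For $x\in E$ with $z(x)=0$, we compute

$$D_u(\theta x)=u(x)\theta,\qquad D_u\psi_1=-2u(m)\theta,\qquad D_u\psi_2=0,$$

$$z^3(\theta x)=0,\qquad z^3\psi_1=4\ell,\qquad z^3\psi_2=2\theta .$$

This proves condition 1. A general element of $\mathcal V_6$ has degree $5$, so condition 2 follows as for $\mathsf C_5$. Lemma 5.3 with $j=0$ gives type $(6,16,1)$.

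**Construction $\mathsf D_6$.** Let $Y\cong\mathbb P^2$ be the space of planes $F\subset E$, with hyperplane class $\beta$. Take

$$\mathcal A=\mathcal B=\mathbb C\oplus F,\qquad\mathcal V=P_{\le1}\oplus FE\oplus\operatorname{Sym}^3F .$$

Then $\mathcal V$ has rank $13$. Both $F^\perp$ and $\mathfrak m^2$ send $\mathcal V$ into $\mathbb C\oplus F$. A general element has rank $6$, and its cubic part determines $F$. Finally, $\kappa=(-3+2+6)\beta=5\beta$. Lemma 5.3 with $j=0$ gives type $(6,15,-1)$. ∎

## 7. The counterexamples

**Proposition 7.1.** *Suppose that $e=5$ and $n=3$, or that $e=3$ and $n\ge4$. Then there is a product $\Gamma$ of algebras $\Gamma_k$ in $e$ variables, and a subspace $V\subset\Gamma$, such that $V^\perp\cap\Sigma_n(\Gamma)=0$ and $Q_n(\Gamma,V)\ne0$.*

*Proof.* We verify the hypotheses of Lemma 5.1 in each case.

*The case $e=5$, $n=3$.* The cone $\Sigma_3(\Gamma_2)$ consists of the polynomials whose quadratic part has rank at most one. It has dimension $11$. Use $\mathsf Q$, which has type $(3,11,1)$.

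*The cases $e=3$, $n=5,6$.* For $s\le11$, the subschemes of length $s$ in $\mathbb A^3$ supported at the origin form a family of dimension $2(s-1)$ [JK, Theorem 1.3]. Hence $\dim\Sigma_n(\Gamma_k)\le3n-2$ for $n=5,6$. Use $\mathsf C_5$ and $\mathsf C_6$.

*The remaining cases with $e=3$.* We first stratify $P_{\le3}$ by rank. Let $\phi$ have degree at least $2$, with cubic part $c$ and quadratic part $q$. Let $F\subset E$ be the smallest subspace with $c\in\operatorname{Sym}^3F$. Put $f=\dim F$, and let $h$ be the rank of the image of $q$ in $\operatorname{Sym}^2(E/F)$.

The module of derivatives of $\phi$ has a basis consisting of $\phi$, of $f$ elements of degree two, of a basis of $F+F^\perp\cdot q$, and of $1$. So $\phi$ has rank $2+2f+h$. The stratum with invariants $(f,h)$ has dimension

$$c_f+10-\binom{4-f-h}{2},\qquad(c_0,c_1,c_2,c_3)=(0,3,6,10).$$

Including the polynomials of degree at most one, the locus of rank exactly $s$ has the following dimension.

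| $s$ | 1 | 2 | 3 | 4 | 5 | 6 | 7 | 8 |
|---|---|---|---|---|---|---|---|---|
| in $P_{\le2}$ | 1 | 4 | 7 | 9 | 10 | – | – | – |
| in $P_{\le3}$ | 1 | 4 | 7 | 10 | 12 | 15 | 16 | 20 |

Every entry is at most $5s/2$, and rank is additive over products of algebras. So any product $\Gamma$ of copies of $\Gamma_2$ and $\Gamma_3$ satisfies $\dim\Sigma_n(\Gamma)\le\lfloor5n/2\rfloor$. Lemma 5.2 gives the following types.

| Product | Type | Range |
|---|---|---|
| $\mathsf C_4^a$ | $(4a,\ 10a,\ a)$ | $a\ge1$ |
| $\mathsf C_4^a\times\mathsf Q$ | $(4a+3,\ 10a+7,\ a)$ | $a\ge1$ |
| $\mathsf C_4^a\times\mathsf D_5$ | $(4a+5,\ 10a+12,\ a)$ | $a\ge1$ |
| $\mathsf C_4^a\times\mathsf D_6$ | $(4a+6,\ 10a+15,\ a-1)$ | $a\ge2$ |

In each row $N=\lfloor5n/2\rfloor$ and $\epsilon\ge1$. These rows cover all $n\ge4$ except $5$, $6$ and $10$.

For $n=10$, use $\mathsf C_4\times\mathsf Q\times\mathsf Q$. This gives type $(10,24,1)$ for $\Gamma=\Gamma_3\times\Gamma_2\times\Gamma_2$. The entries for $P_{\le2}$ are at most $7s/3$, and those for $P_{\le3}$ are at most $(7s+4)/3$. Hence $\dim\Sigma_{10}(\Gamma)\le\lfloor74/3\rfloor=24$. ∎

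It remains to realize these subspaces by complete linear systems.

**Proposition 7.2.** *Let $e,n,\Gamma,V$ be as in Proposition 7.1, and let $d\ge e$. There is a smooth complete intersection $X\subset\mathbb P^r$ of dimension $d$ such that $B=\mathcal O_X(1)$ is $(n-1)$-very ample and $K_{n-1,1}(X,B;L)\ne0$ for $L\gg0$.*

*Proof.* Choose a surjection $\Gamma'\to\Gamma$, where $\Gamma'$ is a product of copies of $\mathbb C[t_1,\dots,t_d]/\mathfrak m^s$ and $s\ge n$. Let $V'\subset\Gamma'$ be the preimage of $V$. Then $V'^\perp=V^\perp$, so $V'$ surjects onto every quotient algebra of $\Gamma'$ of dimension at most $n$. In particular, $V'$ embeds $Z=\operatorname{Spec}\Gamma'$ in a projective space $\Pi$ of dimension $\pi=\dim V'-1$.

Put $C=\max_{1\le l\le n}\dim\operatorname{Hilb}^l(\mathbb P^{\pi+l-1})$. Choose $r>\max(nd+C,\ \pi+n)$, and embed $\Pi$ linearly in $\mathbb P^r$. Let $X$ be the intersection of $r-d$ general hypersurfaces containing $Z$, of a degree $t\ge\operatorname{length}(Z)+n$.

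*Smoothness.* The sheaf $\mathcal I_Z(t)$ is globally generated. So $X$ is smooth of dimension $d$ away from $Z$, by Bertini's theorem. At each point of $Z$ the embedding dimension of $Z$ is $d$, so the $r-d$ equations have independent differentials there. Thus $X$ is a smooth complete intersection. In particular, it is connected and linearly normal.

Comparing lengths shows that each component of $Z$ equals $\operatorname{Spec}\mathcal O_{X,x}/\mathfrak m_x^s$. Therefore $Z$ contains every subscheme of $X$ of length at most $n$ that is supported on $Z$.

*Very ampleness of order $n-1$.* Let $\zeta\subset\mathbb P^r\setminus Z$ have length $l$, with $1\le l\le n$. Call $\zeta$ *bad* if the linear forms vanishing on $\Pi$ do not surject onto $H^0(\mathcal O_\zeta(1))$. A bad $\zeta$ lies in a linear space of dimension $\pi+l-1$ containing $\Pi$. So the bad subschemes of length $l$ form a family of dimension at most $(l-1)r+C$.

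By the choice of $t$, the space $H^0(\mathcal I_Z(t))$ surjects onto $H^0(\mathcal O_\zeta(t))$. Containing $\zeta$ therefore imposes $l(r-d)$ conditions on the equations of $X$. Since $l(r-d)>(l-1)r+C$, a general $X$ contains no bad subscheme.

Now let $\zeta\subset X$ have length $n$. Write $\zeta=\zeta_0\sqcup\zeta_1$, with $\zeta_0\subset Z$ and $\zeta_1$ disjoint from $Z$. Linear forms surject onto $H^0(\mathcal O_{\zeta_0}(1))$ by the property of $V'$. Those vanishing on $\Pi$ surject onto $H^0(\mathcal O_{\zeta_1}(1))$. So $B$ is $(n-1)$-very ample.

*Nonvanishing.* Extend the given trivialization of $B|_Z$ to an affine neighbourhood $\operatorname{Spec}R$ of $Z$ in $X$. By linear normality, the image of $H^0(B)$ in $\Gamma'$ is $V'$. Hence $Q_n(R,H^0(B))$ surjects onto $Q_n(\Gamma,V)\ne0$. Now apply Lemma 2.1. ∎

**Proof of Theorem A.** The implication $\Rightarrow$ in $(*)$ always holds, by [A, Theorem A]. The implication $\Leftarrow$ holds for $d=1$ by [EL1], for $p\le1$ by [ELY], for $d=2$ by §3.4, and for $p=2$, $d\le4$ by Proposition 4.1.

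The remaining pairs are those with $p=2$ and $d\ge5$, and those with $p\ge3$ and $d\ge3$. Propositions 7.1 and 7.2, with $n=p+1$, give a counterexample for each of them. ∎
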